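\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bc}{{\bf c}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Blow Up and Loss of H\"older Continuity for the Surface Quasi-Geostrophic Equation and Its Modifications Arbitrarily Close to 2D Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\bf Abstract}\\
The active scalar equations with velocity $\nabla^\bot(-\Delta)^{-1+\beta/2}\theta$ connect the 2D Euler equations ($\beta=0$) to the surface quasi-geostrophic (SQG) equation ($\beta=1$). We prove that, for every $0<\beta\le1$, some smooth, nonnegative, compactly supported initial datum leads to blow up in finite time. This holds on the plane and on the torus, with no force and no boundary. Thus Euler is the only globally regular equation in this range. Moreover, the solution has a weak continuation which, at a finite time, belongs to no H\"older space and to no $H^s$ with $s>1/2$. The proof builds a cascade of thin fronts for an inviscid regularization of the equation. Each front carries a small wave, and the flow next to that wave creates the following front.

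\section{Introduction}
Let $\Omega$ be the plane $\R^2$ or the torus $\R^2/\mathbb{Z}^2$, and let $0\le\beta\le1$. This paper concerns the inviscid, unforced system
\begin{align}
&\partial_t\theta+\text{div}(\bv\theta)=0,\notag\\
&(-\Delta)^{1-\beta/2}\psi=\theta,\qquad \bv=\nabla^\bot\psi=(-\partial_y\psi,\partial_x\psi),\label{sqg}\\
&\theta(\cdot,0)=\theta_0.\notag
\end{align}
On the torus the mean of $\theta$ is subtracted in the equation for $\psi$. For $\beta=1$ this is the SQG equation for the surface temperature of a rapidly rotating stratified fluid. For $\beta=0$ it is the vorticity form of the 2D Euler equations. The intermediate cases are known as the modified SQG equations \cite{PHS}. Smooth data give a unique classical solution on a maximal interval $[0,T^*)$, and $\int_0^{T^*}\|\nabla\theta\|_{L^\infty}dt=\infty$ if $T^*$ is finite \cite{CMT,CCW}.

For $\beta=0$ all smooth solutions are global, and this survives a double logarithmic loss in the velocity law \cite{CCW}. Whether $T^*$ can be finite for $\beta=1$ was asked by Constantin, Majda and Tabak \cite{CMT}, because of the analogy with the 3D Euler equations. Their hyperbolic saddle scenario was excluded in \cite{cord}, and Khouider and Titi \cite{KT} later proposed an inviscid regularization as a test for blow up. Growth of derivatives was proved in \cite{KN,HK}. Singularities are known for solutions of infinite energy \cite{CC}, and for part of the modified family on the half-plane, where the boundary is essential \cite{KRYZ,Z}. More recently, the multiscale method of C\'ordoba and Mart\'inez-Zoroa \cite{CM} (see also \cite{ABC}) has led to unforced blow up for the 3D Euler and porous media equations \cite{OAI,Zh}. Those proofs amplify short waves exponentially, a mechanism which the odd velocity law in (\ref{sqg}) does not offer. The closest result for this family is \cite{CDLM}, which gives blow up in the more singular range $1<\beta<2$ with a force of finite Sobolev regularity.

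We prove that $T^*$ can be finite for every $0<\beta\le1$, however small. We also show that much more than the gradient bound is lost. There are a nonnegative $\theta_0\in C_c^\infty(\Omega)$, a time $T<\infty$ and a bounded weak solution $\theta$, equal to the classical one while the latter exists, such that
\begin{equation}\label{rough}
\limsup_{e\to0}\ |e|^{-s}\,\|\theta(\cdot+e,T)-\theta(\cdot,T)\|_{L^p}=\infty\qquad\text{for all }1\le p\le\infty,\ s>1/p.
\end{equation}
On this scale of spaces $\theta(T)$ is no better than a function with a jump across a curve. We do not claim that $T$ is the first singular time, or that the weak continuation is unique. The method does not cover $\beta>1$.

The mechanism is as follows. Next to a thin front carrying a small wave, the fluid moves like a pendulum in its phase plane (Kelvin's cat's eyes). We call such a region a cell. One saddle of the cell turns a much weaker smooth step into an extremely thin front. A still weaker packet of scalar, the carrier, then passes by and ripples this front. The next saddle compresses the ripple until it generates a new and much faster cell. For this to work, two separatrices must be tangent to high order. The tangency is imposed by a fixed point argument on the initial data, carried out for a globally regular approximation of (\ref{sqg}). Only a small window around each front has to be controlled.

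Several ingredients come from earlier work. The use of layers, each driving the next, follows \cite{CM,CDLM}, and placing all of them in the initial datum follows \cite{OAI,Zh}. The sharp front equation is that of \cite{Ro,HS}. The functional of section 6 is a localized form of the pseudomomentum used in \cite{Dr}. The confinement argument of section 7 combines the symmetrization of \cite{MP,ISG} with De Giorgi's iteration. Separatrices are adjusted by Melnikov's method; for the use of high order tangencies to produce prescribed small scale dynamics, compare \cite{GTS}.

Section 2 introduces the regularized problem and the cells, and section 3 describes the particle paths in a cell. In sections 4 and 5 we construct a sharp front and the wave on it. In section 6 we show that the true solution is extremely close to this front, and in section 7 that the front produces a new cell. In section 8 we solve the fixed point problem, remove the regularization and prove (\ref{rough}).

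\section{The regularized problem}
Fix $0<\beta\le1$. After multiplying $\theta$ by a constant we have $\psi=G*\theta$ with $G(z)=|z|^{-\beta}$. On the torus this holds near the origin up to a smooth even function. Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Put
\[G_\rho(z)=\chi(|z|/\rho)|z|^{-\beta},\qquad R^\rho f=\nabla^\bot(G-G_\rho)*f.\]
For a small length $\alpha>0$ we consider
\begin{equation}\label{pb}
\partial_t\theta+\bv\cdot\nabla\theta=0,\qquad \bv=R^\alpha\theta.
\end{equation}
The kernel is smooth. Hence smooth data give global smooth solutions, which depend continuously on the data and are transported by an area preserving flow. A \emph{particle} is a trajectory of this flow.

We write $R_\rho=R^\alpha-R^\rho$ for the near field. Its kernel is odd, is bounded by $C|z|^{-1-\beta}$, and vanishes for $|z|\ge\rho$. Let the support of $f$ have measure at most $1$, let $k\ge1$ and $2\le p<\infty$. Then, uniformly in $\alpha\le\rho\le1/4$,
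\begin{equation}\label{R}
\begin{aligned}
\|R^\rho f\|_{L^\infty}&\le C\log(1/\rho)\|f\|_{L^\infty},&\|\nabla^kR^\rho f\|_{L^\infty}&\le C_k\rho^{1-\beta-k}\|f\|_{L^\infty},\\
\|R^\alpha f\|_{L^p}&\le C_p\|f\|_{L^\infty},&\|R_\rho f\|_{L^p}&\le C_p\rho^{1-\beta}\|f\|_{L^p}.
\end{aligned}
\end{equation}
For $\beta=1$ the second line is the Calder\'on--Zygmund inequality.

\subsection{Scales}
One step of the cascade depends on an integer $n$, large in terms of $\beta$, and on a number $\delta$, small in terms of $n$. The front has a jump $\delta^\beta$, so that it acts on itself at the rate $(\delta/r)^\beta$ at the length $r$. Set
\[\eps=\frac{10}{n^2},\quad \nu=\frac4{2n-1},\quad\Lambda=\log\frac1\delta,\quad N=100n\Lambda,\quad r_0=\delta^\eps,\quad M=\delta^{-\eps^2},\quad b=M^{-5/4}.\]
Objects of the next step carry the index $+$. Its parameters are
\[n_+\in\{n,n+1\},\qquad\delta_+=\exp(-\delta^{-\eps^3}),\qquad\text{so that }N_+=O(M^\eps).\]

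The symbols $O$, $o$, $\asymp$ refer to $\delta\to0$ with $n$ fixed. We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le\Lambda^qY$, where $q$ depends only on $\beta$, $n$ and the number of derivatives involved. In the expressions $M^C$ and $\delta^{C/n}$ the constant $C$ depends only on $\beta$. In particular $r_0M^C\le M^{-10}$. A quantity is \emph{negligible} if it is $\tO(\delta^{40n})$.

Throughout sections 2--7 we have $\alpha\le\delta_+$, $0\le t\le1$ and
\[\theta=\omega+\theta^s+\theta^c+\theta^+\le1 .\]
The four terms are the earlier layers, the step, the carrier and the later layers. Each is transported by $\bv$ and is initially supported in $|z|\le1/3$. We assume
\begin{equation}\label{sizes}
\omega\ge0,\qquad0\le\theta^s\le\delta^\beta,\qquad|\theta^c|\le\min(\theta^s,\delta^{7/4}),\qquad0\le\theta^+\le4\delta_+^\beta .
\end{equation}

\subsection{Cells}
Two constants $\gamma_0\in(0,\frac1{10})$ and $L\ge1$, depending only on $\beta$, will be fixed in Lemma \ref{distortion}. Choose a smooth $U>0$, constant near $+\infty$, such that
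\[U(s)=e^{-s}\ \text{ for }s\le0,\qquad1-\gamma_0\le U\le1\ \text{ on }[0,L+2],\qquad U'(L)<0<U'(L+1).\]
Define $s_1\le\Lambda$ by $r_0e^{-(1+\nu)s_1}=\delta r_0^{-n/\beta}$, and let $s_2=s_1+L+2$. For $\bc\in\R^{n+1}$ with $|\bc|\le N^{-3/2}$ put
\[a(s)=\frac{U''}{U}(s-s_1)+N^{-3}s+\sum_{k=0}^nc_ka_k(s).\]
The functions $a_k\in C_c^\infty(-1,1)$ are chosen in Lemma \ref{sep}. The first term equals $1$ for $s\le s_1$.

We use moving charts $(\xi,\zeta,s)$ of the form
\[t=t(s)=t_0+s/\Sigma,\qquad z=Z(t)+\mathsf O(t)(\lambda_1\xi,\lambda_2\zeta),\]
where $\mathsf O(t)$ is orthogonal, $\Sigma\ge1$ and $0<N\lambda_2\le\lambda_1\le1$. Let $Q$ be the space-time region $|\xi|\le10N$, $|\zeta|\le10$, $|s|\le N$, whose times are assumed to lie in $[0,1]$. Given a length $\varrho$, let $\bu=R^\varrho\omega$, and let $Y_t$ be the flow of $\bu$ from time $0$.

A \emph{chain} is a piecewise $C^1$ path $z(t)$ with finitely many jumps. Its \emph{cost} is $\int|\dot z-\bu(z,t)|\,dt$ plus the total length of the jumps. For $t\le t(N)$, let $\Phi(z,t)$ be the infimum of the costs of the chains that start at $(z,t)$ and end in $Q$. This function is $1$-Lipschitz in $z$, Lipschitz in $t$, and nondecreasing along the orbits of $\bu$. The \emph{tube} is the set $\{\Phi\le2\varrho\}$.

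We say that $\omega$ has an \emph{$(n,\delta,\bc)$-cell} if there are a chart and a length $\varrho$ such that $\Sigma$, $1/\lambda_2$, $1/\varrho$, $|\dot Z|$, $|\dot{\mathsf O}|$ are at most $\Lambda^{n^6}$, and the following conditions hold.
\begin{itemize}
\item[(C1)] Written in the chart, $\bu$ is a field $V=(\zeta,\ a(s)\sin\xi)+O(N^{-10})$ on $Q$. The error is measured in $C^{n+3}_{\xi,\zeta}$.
\item[(C2)] The integral of $\omega(\cdot,t)$ over $\{\Phi(\cdot,t)\le4\varrho\}$ is at most $\delta^{100n}$, and it is zero for $t=0$.
\item[(C3)] $|\nabla Y_t|\le\delta^{-1/n}$ for $t\le t(-N)$, along every orbit which is in $Q$ at $s=-N$.
\end{itemize}
We assume from now on that $\omega$ has such a cell. By (\ref{R}) and the equation for $\omega$, all space derivatives of $\bu$ and of $\partial_t\bu$ are $\tO(1)$. Our aim is to show that $\omega+\theta^s+\theta^c$ has an $(n_+,\delta_+,\bc_+)$-cell, for any given admissible $\bc_+$, provided that three matching conditions (M1)--(M3) hold.

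\section{Particle paths in a cell}
\begin{lemma}\label{shadow}
Suppose $|\nabla Y_t|\le D\le\delta^{-\beta/20}$ along an orbit of $\bu$ on $[0,t_1]$. Then $\nabla^kY_t\lesssim D^{3k}$ along it. If a chain on $[0,t_1]$ of cost at most $\delta^{3\beta/4}$ meets this orbit, then both the chain and the orbit through its initial point stay within $\delta^{\beta/2}$ of it.
\end{lemma}
{\em Proof:} Since $\det\nabla Y_t=1$, the linearized flow between any two times has norm at most $D^2$. Duhamel's formula and induction give $\nabla^kY_t\lesssim D^{3k-2}$. The same formula and a continuity argument bound the two deviations by $2D^2\delta^{3\beta/4}$ and $4D^3\delta^{3\beta/4}$. \hfill$\Box$

\subsection{The separatrices}
The exact pendulum has the separatrix $\zeta=g_0(\xi)=2\sin(\xi/2)$, which carries the orbit $\xi_0(s)=4\arctan e^s$ from the saddle $\xi=0$ to the saddle $\xi=2\pi$. We define graphs $\zeta=g(\xi,s)$ transported by $V$ as follows. For $-N\le s\le0$ and $|\xi|\le3\pi/2$ we start from $g_0$ at $s=-N$. For $0\le s\le s_1$ and $|\xi-2\pi|\le3\pi/2$ we solve backward from $g_0$ at $s=s_1$. Their mismatch is $D(\xi)=g(\xi,0-)-g(\xi,0+)$.

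On each of the two intervals, let $z_c=(\xi_c,g(\xi_c,s))$ be the orbit with $\xi_c(0)=\pi$. We continue it, together with the graph near it, up to $s=s_2$. Let $\tilde\sigma(s)$ be the derivative of $V_1(\xi,g(\xi,s),s)$ at $\xi=\xi_c$.

\begin{lemma}\label{sep}
These graphs exist, their first $n+1$ derivatives in $\xi$ are $O(1)$, and all higher ones are $\tO(1)$. Up to an error $O(N^{-3/2})$, the rate $\tilde\sigma$ equals $-\tanh s$ for $s\le s_1$ and $(U'/U)(s-s_1)$ for $s\ge s_1$. The $a_k$ can be chosen, depending only on $n$, so that
\begin{equation}\label{mel}
D^{(k)}(\pi)=c_k+O(N^{-2}),\qquad0\le k\le n.
\end{equation}
\end{lemma}
{\em Proof:} The graphs solve $g_s+V_1(\xi,g,s)g_\xi=V_2(\xi,g,s)$. Consider $s\le0$. As long as $g$ is $C^1$-close to $g_0$, the characteristics leave the interval through its ends, and they spend a bounded time in $|\xi|\ge\pi/2$. Along them $\partial_\xi^k(g-g_0)$ is damped at the rate $(k+1)\cos(\xi/2)+o(1)$. Its source consists of lower derivatives and of derivatives of $V-(\zeta,\sin\xi)$.

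A continuity argument and induction on $k$ therefore give $g-g_0=O(N^{-2})$ in $C^{n+1}$ for $s\le-1$, and $O(N^{-3/2})$ up to $s=0$. They also give $\tO(1)$ for the higher derivatives. The interval $[0,s_1]$ is treated in the same way with time reversed. The equation for $\xi_c$ is stable in the direction of increasing $|s|$, so $\xi_c=\xi_0+O(N^{-3/2})$. This gives the formula for $\tilde\sigma$, because $\cos(\xi_0/2)=-\tanh s$. On the bounded interval $[s_1,s_2]$ the tangent vector is proportional to $(U,U')+O(N^{-3/2})$.

On $[-1,1]$, adding a function $\hat a$ to $a$ changes $g$ to first order by a solution of $\hat g_s+(g_0\hat g)_\xi=\hat a\sin\xi$. Hence it changes $(g_0D)(\xi_0(s'))$ by
\[\int\hat a(s)\,(2\operatorname{sech}^2)'(s+s')\,ds.\]
The derivatives of $\operatorname{sech}^2$ have poles of different orders, so they are linearly independent. Thus every $n$-jet at $\pi$ is attained, and we take for the $a_k$ a dual basis. The remaining error is $O(N^{-2}+|\bc|^2)$. \hfill$\Box$

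\medskip
The term $N^{-3}s$ makes the eyes grow slowly. As a result, the fluid on the two sides of the separatrix comes from opposite sides of the cell. Put $\tilde d=\zeta-g(\xi,s)$.

\begin{lemma}\label{pure}
Let a chain of cost at most $\delta^{3\beta/4}$ start at $t=0$. Suppose that it ends at a time $s\in[-N/2,0]$, within $\delta^{\eps/2}$ of $z_c$ in the chart, with $\tilde d=\tilde d_1$ and $|\tilde d_1|\ge\delta^{\beta/2}$.
\begin{itemize}
\item[(i)] At all earlier times $s\ge-N$ at which it is within $\delta^{\eps/2}$ of $z_c$, the quantity $\tilde d$ has the sign of $\tilde d_1$, and $|\tilde d_1|\lesssim|\tilde d|$.
\item[(ii)] At $s=-N$, the orbit of $\bu$ through its initial point lies in $|\xi|\le5N$, $|\zeta|\le5$. There $\xi\le-1$ if $\tilde d_1>0$, and $\xi\ge1$ if $\tilde d_1<0$.
\item[(iii)] If the chain is an orbit, then $|\nabla Y_t|\le\delta^{-2/n}|\tilde d_1|^{-4}$ along it.
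\end{itemize}
\end{lemma}
{\em Proof:} We follow the chain backward. Its cost is smaller than the quantities below by a power of $\delta$, so we omit it from the equations. We have $\tilde d'=-(g_\xi+O(N^{-10}))\tilde d$. After a time $20\log N$ the chain is still within $N^{-2}$ of $z_c$, hence within $O(N^{-2})$ of the origin. In this time $\tilde d$ has changed by a factor $N^{O(1)}$. At earlier times $a=1+N^{-3}s$, and the energy $H=\zeta^2/2+a(\cos\xi-1)$ satisfies
\begin{equation}\label{H}
H=N^{-3}\int(1-\cos\xi)\,ds+O(N^{-4}),
\end{equation}
where the integral runs over the backward time elapsed since then. In particular $H=O(N^{-2})$, $|\zeta|\le3$ and $|\xi|\le4N$.

In the strip $|\xi|\le\pi/2$, the quantity $|\tilde d|$ grows backward at a rate at least $1/2$. So the chain leaves the strip within a time $2\log(1/|\tilde d_1|)+O(\log N)<N/4$. While it crosses $1\le|\xi|\le\pi/2$, the sign of $\zeta$, and therefore that of $\tilde d$, is opposite to the sign of $\xi$. After this crossing (\ref{H}) gives $\zeta^2\ge2H\ge C^{-1}N^{-3}$. Thus $\zeta$ keeps its sign and $|\xi|\ge3/2$, back to $s=-N$. This proves (i). Statement (ii) follows from (C3) and Lemma \ref{shadow}.

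For (iii), Gr\"onwall's lemma gives a factor $\tO(|\tilde d_1|^{-4})$ up to the exit from the strip. Beyond it, let $(J_1,J_2)$ solve the linearized equations, and put $p_1=J_1/\zeta$ and $p_2=N^3(\zeta J_2-aJ_1\sin\xi)$. Then
\[p_1'=N^{-3}\zeta^{-2}p_2+O(N^{-5}|p|),\qquad p_2'=-\zeta\sin\xi\ p_1+O(N^{-5}|p|).\]
Since $H=O(N^{-2})$, each passage of a saddle takes a time at least $C^{-1}\log N$. Hence $\int|\zeta|\,ds=O(N/\log N)$. The norm $|p_1|(\log N)^{-1/2}+|p_2|$ therefore changes by a factor at most $\exp O(N/\sqrt{\log N})=\delta^{-o(1)}$. Together with (C3) this proves (iii). \hfill$\Box$

\subsection{The window and the good particles}
Take a rigid frame whose $x$-axis is tangent to the graph of $g$ at $z_c$, and whose $y$-axis points to the side $\tilde d>0$. The tangent is transported by the flow. So in this frame the gradient of $\bu$ at $z_c$ has the form
\[S(t)=\begin{pmatrix}\sigma&\sigma_1\\0&-\sigma\end{pmatrix}=\tO(1).\]
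For $s>0$ the function $\sigma$ has Lipschitz constant $\tO(1)$. Since $\lambda_2\le\lambda_1/N$, we have $\sigma=\Sigma(\tilde\sigma+O(N^{-2}))$. The stretching factors $\mu=\exp\int_{t_0}^t\sigma$ and $\tilde\mu=\exp\int_0^s\tilde\sigma$ thus satisfy
\[\mu=(1+o(1))\tilde\mu\asymp e^{-|s|}.\]

Let $\tau(s)=s$ for $s\le0$ and $\tau(s)=\nu s$ for $s\ge0$. Define
\[r=r_0\tilde\mu e^{-\tau},\qquad w=\lambda_1r_0\mu e^{-\tau},\qquad
\rho=\begin{cases}\rho_0,&s\le0,\\ \rho_0\mu^{-1}e^{-(2+\nu)s},&s\ge0.\end{cases}\]
Here $\rho_0=\lambda_1r_0\Lambda^{-q}$, with $q$ so large that
\begin{equation}\label{shear}
|\sigma_1|\rho\le\nu\Sigma w/10.
\end{equation}
The lengths $r,w,\rho$ agree up to powers of $\Lambda$, and
\[r\lesssim r_0,\qquad(\delta/r)^\beta\lesssim r_0^n\qquad\text{for }s\le s_2.\]
We shall control the solution in a \emph{window} $|x|\le Kw$, $|y|\le K\rho$, in the frame of Lemma \ref{front} below. The constant $K$ is large and depends on $n$. It is reduced finitely many times without comment.

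The difference between $\bv$ and the smooth field $\bu+R^\rho\theta^s$ is
\[\bv'=R_\varrho\omega+R_\rho\theta^s+R^\alpha(\theta^c+\theta^+).\]
We call a particle \emph{good} if $\int|\bv'|\rho^{\beta-1}dt\le\delta^{\beta-\eps}$. The integral is taken over the times $t\le t(s_2)$ that the particle spends in the tube. By (C2), the norm of $R_\varrho\omega$ in $L^2$ of the tube is $O(\delta^{50n})$. The other terms are $O(\delta^\beta\rho^{1-\beta})$ in every $L^p$, $2\le p<\infty$. By incompressibility and Chebyshev's inequality, \emph{the bad particles have measure at most $\delta^{90n}$}.

While it is in the tube, a good particle follows a chain of cost at most $\delta^{\beta-2\eps}$, and $\int|\bv'|\rho^{-1}dt\le r_0$ along it. By continuity, a good particle with $\Phi\le\varrho$ at some time was in the tube at all earlier times.

\section{A smooth front}
For a function $\eta(x)$ we write $\Delta\eta=\eta(x+h)-\eta(x)$. The near field of the scalar $\delta^\beta1_{y<\eta}$ is
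\begin{equation}\label{near}
\delta^\beta\nabla^\bot G_\rho*1_{y<\eta}=\delta^\beta\int G_\rho\big(h,y-\eta(x+h)\big)\big(1,\eta_x(x+h)\big)\,dh.
\end{equation}
The front $y=\eta$ therefore moves in an external field $W$ according to
\begin{equation}\label{fe}
\eta_t=(W_2-\eta_xW_1)(x,\eta)+\delta^\beta\int G_\rho(h,\Delta\eta)\,\Delta\eta_x\,dh .
\end{equation}
We say that $\eta$ \emph{solves} (\ref{fe}) if the residual is negligible in $C^2$ on the window. From now on $W$ is $\bu+R^\rho\theta^s$, written in the moving frame. Thus the distant part of $\theta^s$, about which we know only (\ref{sizes}), is treated as a given force.

\begin{lemma}\label{front}
There is a vector ${\bf p}=\tO(r_0)$ in $\R^{n+1}$, depending continuously on the solution, the chart and $\bc$, with the following property. Assume
\begin{equation}
D^{(k)}(\pi)=p_k,\qquad0\le k\le n.\tag{M1}
\end{equation}
Then for $-N\le s\le s_2$ there are a continuous rigid frame and a solution $\eta_0$ of (\ref{fe}) in it. Together with the tangential speed
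\[v_0(x,t)=W_1(x,\eta_0)+\delta^\beta\int_{|h|>\delta}G_\rho(h,\Delta\eta_0)\,dh,\]
it satisfies $\eta_0(0,t)=v_0(0,t)=0$, $W(0,t)\lesssim\delta^\beta\rho^{1-\beta}$ and, on the window,
\begin{equation}\label{flat}
\partial_x^k\eta_0,\quad\partial_x^k(v_0-\sigma x),\quad\nabla^k(W-Sz)\ \lesssim\ r_0r^{1-k},\qquad k\ge1.
\end{equation}
For $s\le0$ the front is within $\tO(\delta^\beta)$ of the graph of $g$.
\end{lemma}
{\em Proof:} We work first in the chart, where $R^\rho\theta^s$ becomes a field $V^f$. By (\ref{R}), $V^f\lesssim\delta^\beta$ and $\nabla^kV^f\lesssim(\delta/r)^\beta r^{1-k}$ for $k\ge1$.

For $s\ge0$ we remove the constant part of $V^f$ by a translation $\tilde z=(\tilde\xi,\tilde\zeta)$ which solves
\[\tilde z'=(V+V^f)(z_c+\tilde z)-V(z_c).\]
In the variables $\tilde\xi$ and $\tilde\zeta-g_\xi\tilde\xi$, the linear part is triangular with diagonal $\tilde\sigma,-\tilde\sigma$. We make the first variable vanish at $s=0$ and the second at $s=s_2$. Since $\tilde\mu\asymp e^{-s}$, this linear problem has a bounded inverse. The contraction principle gives a solution $\tilde z\lesssim\delta^\beta$. For $s<0$ we set $\tilde z=0$. In the translated chart the external field is $V$ plus a perturbation whose derivatives of order $k\ge0$ are $\tO(r_0^nr^{1-k})$ at distance $\tO(r)$ from $z_c$.

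We seek the front in the form $\zeta=g+rE(X,s)$, with $X=(\xi-\xi_c)/r$. Since $V$ is divergence free, its contribution to the equation for $rE$ is $-\partial_\xi\int_0^{rE}V_1(\xi,g+\zeta')\,d\zeta'$. Thus (\ref{fe}) becomes
\begin{equation}\label{E}
E_s+\tau'XE_X+(2\tilde\sigma-\tau')E=\mathcal F[E].
\end{equation}
Here $\mathcal F[0]\lesssim r_0^n$ in every $C^k$, and $\mathcal F[0]\lesssim\delta^\beta/r_0$ for $s\le0$. On functions of size $\tO(r_0)$, the map $\mathcal F$ has Lipschitz constant $\tO(r_0)$ from $C^{k+2}(|X|\le K+1)$ to $C^k(|X|\le K)$. Indeed, the Taylor remainder of $V_1$ contributes $r+|E|$, and the perturbation contributes $r_0^n$. The integral in (\ref{fe}) contributes $(\delta/r)^\beta$, because its integrand is $|h|^{-\beta}\Delta\eta_x$ times a smooth function of $h/\rho$ and $\Delta\eta/h$.

To invert the left side of (\ref{E}), put $J=\tilde\mu^2e^{-\tau}$. Then $JE$ has derivative $J\mathcal F$ along the outgoing curves $X=X_0e^{\tau(s)}$. For $s\le0$ we have $J\asymp e^s$, and we integrate forward from $E=0$ at $s=-N$. For $s\ge0$ we have $J\asymp e^{-(2+\nu)s}$, so the monomial $X^k$ grows at the rate $2+\nu-k\nu$. By the choice of $\nu$, this rate is at least $\nu/2$ for $k\le n$ and at most $-\nu/2$ for $k>n$.

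Let $\Pi$ denote the Taylor polynomial of degree $n$ at $X=0$. We integrate $\Pi E$ backward from zero at $s=s_2$. We integrate $(1-\Pi)E$ forward from
\[(1-\Pi)E(0+)=(1-\Pi)\big[E(0-)+r_0^{-1}D(\pi+r_0X)\big],\]
where the term with $D$ is $\tO(r_0^n)$. By Taylor's formula, this procedure is bounded in $L^\infty_sC^k_X$ for each $k>n$.

Now iterate, starting from $E=0$. All iterates are $\tO(r_0^n)$, and they are $\tO(\delta^\beta/r_0)$ for $s\le0$. Successive differences gain a factor $\tO(r_0)$. The loss of derivatives is harmless, since the bounds hold in every $C^k$. We stop after a number of steps depending only on $n$, when the residual is negligible. The resulting front is continuous at $s=0$ exactly when
\[\Pi D(\pi+r_0X)=\tilde\zeta(0)+r_0\Pi\big[E(0+)-E(0-)\big].\]
This is (M1), with $p_k\lesssim r_0^{n+1-k}$.

It remains to choose the frame. We use the axes of section 3.2, turned for $s\ge0$ by a constant angle $\tO(r_0^n)$ so that they are continuous. The origin is the point of the front which has $\xi=\pi$ at $s=0$, and which moves along the front so that $v_0(0,t)=0$. Its abscissa $x_*$ relative to $z_c+\tilde z$ obeys
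\[\dot x_*=(\sigma+\tO(r_0))x_*+\tO(rr_0^n),\qquad x_*(t_0\pm)\lesssim r_0^{n+1}.\]
Hence $x_*/r\lesssim r_0^ne^{\nu s_2}\lesssim\delta^{7/n}$, and the origin stays well inside the region where the front was constructed. The stated bounds follow from those for $g$, $E$ and $V^f$. \hfill$\Box$

\medskip
By (\ref{fe}) and (\ref{flat}) we also have $\partial_t\eta_0\lesssim r_0|x|$. By Lemma \ref{sep}, $\sigma$ is negative at $s=s_1+L$ and positive at $s=s_1+L+1$. Our second condition is on a parameter $s_*$ between these two values:
\begin{equation}
\sigma(t_*)=0,\qquad t_*=t(s_*).\tag{M2}
\end{equation}
The next cell will be centered at the time $t_*$.

\section{A wave on the front}
\subsection{Linear waves}
Small waves on the front are governed by the skew-adjoint Fourier multiplier
\[\mathcal L\eta=\delta^\beta\int G_\rho(h,0)\big(\eta_x(x+h)-1_{|h|<\delta}\,\eta_x(x)\big)\,dh .\]
At the wave number $l$ their phase speed is $v_{ph}(l)=\delta^\beta\int G_\rho(h,0)(1_{|h|<\delta}-\cos lh)\,dh$. Up to a relative error which decays rapidly in $l\rho$,
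\begin{equation}\label{group}
l\,v_{ph}'(l)=\gamma_2\,\delta^\beta l^{\beta-1},\qquad\gamma_2=2\lim_{\epsilon\downarrow0}\int_0^\infty e^{-\epsilon h}h^{1-\beta}\sin h\,dh>0.
\end{equation}
In normalized units, the speed of the fluid at height $y$ relative to the wave is
\[\Gamma(y)=\int\Big[(h^2+y^2)^{-\beta/2}-|h|^{-\beta}(1-\cos h)\Big]dh.\]
The derivative $\Gamma'$ is a negative multiple of $y^{-\beta}$, and $\Gamma(0+)\in(0,\infty]$. So $\Gamma$ has a unique zero $y_0$, and $\Gamma(y)\le C\log(2+1/y)$.

We also need $\mathsf K(y)=\int(1+h^2)^{-\beta/2}\cos(yh)\,dh$. This is a positive multiple of $y^{(\beta-1)/2}$ times the modified Bessel function of order $(1-\beta)/2$. It is positive, decays exponentially, and is $O(y^{\beta-1}\log(1/y))$ near zero. Put
\[\gamma_1=-1/\Gamma'(y_0),\qquad\gamma_3=y_0^{1-\beta}\mathsf K(y_0).\]

Let $\mu_*=\mu(t_*)$. Let $\bar\mu=\mu$ for $s\ge0$ and $\bar\mu=1$ for $s\le0$. Define
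\[\lambda_*=\delta M^{-1/\beta},\quad\ell=\lambda_*/\mu_*,\quad\lambda=\ell\bar\mu,\quad m=(\delta/\lambda)^\beta=M(\mu_*/\bar\mu)^\beta,\quad h_0=b\mu_*^2\ell .\]
The wave will be created with length $\ell$ and height $h_0$. At the time $t_*$ it will have length $\lambda_*$ and slope $b$. From the definition of $s_1$,
\[\ell\ge\delta^{C/n},\qquad\mu_*\le\delta^{1-C/n},\qquad\lambda\lesssim r_0^nr .\]
Set also $s_0=20\log M$ and $\Theta(t)=\gamma_2\int_{t_*}^tm\,dt'$. The envelope of the wave encodes the function $a_+$ of the next cell:
\[B(X)=\frac{\gamma_1}{\gamma_3}\,(\chi_1a_+)\big(-\sqrt b\,X/\gamma_2\big).\]
Here $\chi_1$ is a cutoff with bounded derivatives, equal to $1$ on $|s|\le N_++1$ and to $0$ on $|s|\ge N_++2$. Thus $B^{(k)}=O(b^{k/2})$, and the support of $B$ has length at most $M^{2/3}$.

We use the following elementary fact. Let the symbol $\mathsf m(\kappa)$ be $\tO(1)$, with $\mathsf m^{(k)}\lesssim M^{k/2}$ for $|\kappa-1|\le M^{-1/2}$. The part of $B$ with frequencies above $M^{-1/2}/2$ is smaller than any power of $1/M$. Since $\sqrt{bM}=M^{-1/8}$, Taylor expansion of $\mathsf m$ at $1$ gives, in every $H^k$,
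\begin{equation}\label{packet}
\mathsf m(-i\partial_X)(e^{iX}B)=e^{iX}\hat B+\tO(M^{-10}).
\end{equation}
Here $\hat B$ is a combination of derivatives of $B$. In particular it vanishes outside the support of $B$, and $\partial^k(\hat B-\mathsf m(1)B)\lesssim M^{-1/8}b^{k/2}$.

\subsection{The step and the carrier}
Let $\dot F=SF$ and $F(t_0)=I$. This matrix is upper triangular with diagonal $\mu,1/\mu$, and $F\lesssim1/\mu$. For $\kappa,y>0$ define
\[\mathsf k_t(\kappa,y)=\int e^{-i\kappa X}|F(t)(X,y)|^{-\beta}dX=\mu^{\beta-2}y^{1-\beta}e^{i\kappa yF_{12}/\mu}\,\mathsf K(\kappa y/\mu^2).\]
By homogeneity and Fourier inversion,
\[\re\int_0^\infty y^{\beta-1}\mathsf k_t(1,y)\,dy=\pi|F(t)(0,1)|^{-\beta}.\]
The time integral of the right side over $|s|\le s_0$ is at least a negative power of $\Lambda$. The part of the integral with $y\notin[2\varsigma,1/(2\varsigma)]$ is $O(\varsigma^{\beta/4})$, even after taking absolute values. We fix $\varsigma=\Lambda^{-q}$ with $q$ large. Then there is a function $\varphi$, equal to a complex constant times $y^{\beta-1}$ times a fixed cutoff to $[\varsigma,1/\varsigma]$, such that
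\begin{equation}\label{kick}
i\int_{|s|\le s_0}\int\varphi(y)\,\mathsf k_t(1,y)\,dy\,dt=e^{i\Theta(t(s_0))}.
\end{equation}
This function and all its derivatives are $\tO(1)$.

Let $\chi_2$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Define
\begin{align*}
\Psi^s&=\delta^\beta\chi_2(\xi)\,\chi(\xi/10N)\,\chi(\zeta/10)&&\text{in the chart at }s=-N,\\
\Psi^c&=h_0\ell^{\beta-1}\re\big(e^{ix/\ell}B(x/\ell)\varphi(-y/\ell)\big)&&\text{in the frame at }s=0.
\end{align*}
The last matching condition is
\begin{equation}
\theta^s(\cdot,0)=\Psi^s\circ Y_{t(-N)},\qquad\theta^c(\cdot,0)=\Psi^c\circ Y_{t_0}.\tag{M3}
\end{equation}

\begin{lemma}\label{seeds}
Assume (M1) and (M2). The right sides of (M3) are supported in the tube, satisfy the constraints in (\ref{sizes}), and have $C^k$ norms $\tO(\delta^{\beta-Ck/n})$.

Assume also (M3), and let $\lambda_c=\Lambda^{-q}\min(\ell,\rho)$ with $q$ large. Then a good particle with $\theta^c\ne0$ satisfies $y-\eta_0\le-10\lambda_c$ whenever it is in the window. If it starts at $z$, its position in the frame for $|s|\le s_0$ is $F(t)Y_{t_0}(z)+\tO(r_0M^C\ell)$.
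\end{lemma}
{\em Proof:} On the support of $\Psi^c$ we have $\tilde d\le-\delta^{C/n}$. By Lemma \ref{pure}(ii), the step equals $\delta^\beta$ on the support of the carrier. The amplitude of the carrier is $\tO(\delta^{2-C/n})$. The derivative bounds follow from (C3), Lemma \ref{pure}(iii) and Lemma \ref{shadow}.

By Lemma \ref{shadow}, a good particle with $\theta^c\neq0$ stays within $\delta^{\beta/2}$ of its $\bu$-orbit until $s=0$. In the window it obeys
\begin{equation}\label{part}
\dot z=Sz+\tO(r_0|z|+\delta^\beta\rho^{1-\beta})+\bv'.
\end{equation}
This gives its position for $|s|\le s_0$, where $F\lesssim M^{20}$. The bound on $y-\eta_0$ for $s\le0$ follows from Lemma \ref{pure}(i).

Suppose that the particle is in the window at a time $s>0$. By (\ref{part}), the quantities $x/w$ and $y/\rho$ grow at the rates $\nu\Sigma$ and $(2+\nu)\Sigma$, up to small errors and the coupling bounded in (\ref{shear}). Going backward, the particle thus stays in twice the window down to $s=0$. There $d_0=y-\eta_0$ obeys
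\[\dot d_0=(-\sigma+\tO(r_0))d_0+\tO(\delta^\beta+|\bv'|).\]
Therefore $\mu d_0\le-\varsigma\ell/2$, which proves the bound. \hfill$\Box$

\medskip
From now on we assume (M1)--(M3), and we put $W^c=R^{\lambda_c}\theta^c$. For $s\ge s_0$ the phase of the wave is
\[\vartheta(x,t)=\frac x\lambda-\int_{t(s_0)}^t\frac{v_{ph}(1/\lambda)}{\lambda}\,dt'+\Theta(t(s_0)).\]
The last two terms are $\tO(M^C)$.

\begin{lemma}\label{wave}
Equation (\ref{fe}) with the field $W+W^c$ has a solution $\eta=\eta_0+\eta_1$. For $s\le s_0$ it satisfies $\partial_x^k\eta_1\lesssim\delta\lambda^{1-k}$. For $s\ge s_0$,
\begin{equation}\label{eta1}
\eta_1=b\lambda\,(\mu_*/\mu)^2\Big[\re\big(e^{i\vartheta}B_t(\vartheta-\Theta(t))\big)+\tO(M^{-11/12})\Big],
\end{equation}
and the error bound is preserved by $(\lambda\partial_x)^k$. The function $B_t$ vanishes outside the support of $B$, and $\partial^k(B_t-B)\lesssim M^{-1/8}b^{k/2}$.
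\end{lemma}
{\em Proof:} Subtracting the equation for $\eta_0$, we obtain
\begin{equation}\label{lin}
(\partial_t+v_0\partial_x+\sigma-\mathcal L)\eta_1=f^c+\mathcal R_1+\mathcal R_2+\mathcal R_3,
\end{equation}
where $f^c=(W_2^c-\partial_x\eta_0W_1^c)(x,\eta_0)$ and
\begin{align*}
\mathcal R_1&=\big(\sigma-\partial_x[W_1(x,\eta_0)]\big)\eta_1-\partial_x\int_0^{\eta_1}\big[(W_1+W_1^c)(x,\eta_0+y)-W_1(x,\eta_0)\big]dy,\\
\mathcal R_2&=\delta^\beta\int\big[G_\rho(h,\Delta\eta_0)-G_\rho(h,0)\big]\big(\partial_x\eta_1(x+h)-1_{|h|<\delta}\,\partial_x\eta_1(x)\big)dh,\\
\mathcal R_3&=\delta^\beta\int\big[G_\rho(h,\Delta\eta)-G_\rho(h,\Delta\eta_0)\big]\Delta\eta_x\,dh .
\end{align*}
We multiply $v_0-\sigma x$ and the right side by $\chi(x/Kw)$, and solve on the whole line with zero data at $s=-N$. Let $\|f\|_k$ be the $H^k$ norm of the function $X\mapsto\bar\mu h_0^{-1}f(\lambda X)$.

\emph{The linear operator.} If $v_0=\sigma x$, the left side of (\ref{lin}) conserves $\mu^{k+1/2}\|\partial_x^k\eta_1\|_{L^2}$. By (\ref{flat}), the commutators with $v_0-\sigma x$ add a growth rate $\tO(r_0)$. For $s\le0$ the factor $\mu$ is increasing up to a constant. So the forward propagator is bounded in each norm $\|\cdot\|_k$, and also in the norm $\mu^{1/2}\|\cdot\|_{L^2}$.

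\emph{The force.} The carrier has amplitude $\tO(h_0\ell^{\beta-1})$, and its support has area $\tO(\ell^2M^{2/3})$. If $\rho\ge\ell$, we use that the kernel of $R^{\lambda_c}$ has norm $O(\lambda_c^{-1/2-\beta})$ in $L^2$ of the front. If $\rho\le\ell$, we use $W^c\lesssim h_0M^{1/3}$ and $w\lesssim\ell$. Each derivative costs $1/\lambda_c\lesssim1/\lambda$. In both cases
\begin{equation}\label{force}
\|f^c\|_k\lesssim\bar\mu^{1/2}M^{2/3}.
\end{equation}

\emph{The first iterate.} Let $\eta^{(1)}$ solve (\ref{lin}) without the terms $\mathcal R_i$. Then $\|\eta^{(1)}\|_k\lesssim M^{2/3}$. We write $\eta^{(1)}=h_0\mu^{-1}q(X,t)$, with $X=x/(\ell\mu)$, and compute $q$ in $L^2(dX)$. By (\ref{force}), the force acting at the times $|s|\ge s_0$ contributes $\tO(M^{-9})$.

For $|s|\le s_0$ we write $W^c$ as an integral over the particles of the carrier. The bad ones give a negligible term. By Lemma \ref{seeds} and (\ref{flat}), we may move the good ones by $F(t)$ and replace the front by the $x$-axis. This costs $\tO(r_0M^C)$, since they stay at distance at least $\varsigma\ell/2$ from the axis. The force in the equation for $q$ is then the real part of the multiplier $i\kappa\int\varphi(y)\mathsf k_t(\kappa,y)\,dy$ applied to $e^{iX}B$. At these times $\mathcal L$ contributes only $\tO(\delta^{\beta/2})$.

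For $s\ge s_0$, the operator $\mathcal L$ multiplies the Fourier transform of $q$ by $\exp(-i\int\kappa\lambda^{-1}v_{ph}(\kappa/\lambda)\,dt)$. By (\ref{group}), the phase in this factor is, near $\kappa=1$,
\[\kappa\int_{t(s_0)}^t\frac{v_{ph}(1/\lambda)}\lambda\,dt'+\big(\Theta(t)-\Theta(t(s_0))\big)\big(\kappa-1+O((\kappa-1)^2)\big).\]
The affine terms are translations. The remaining factor satisfies the hypothesis of (\ref{packet}), because $\Theta\lesssim M$.

In this computation we may cut off the frequencies of $B$ above $M^{-1/2}$. The resulting explicit function obeys $\|X\partial_Xq\|_{L^2}\lesssim M^C$. So the omitted transport by $v_0-\sigma x=\tO(r_0|x|)$ costs $\tO(r_0M^C)$. By (\ref{packet}) and (\ref{kick}),
\[q=\re\big(e^{i\vartheta}B_t(\vartheta-\Theta)\big)+\tO(M^{-9})\quad\text{in }L^2,\qquad s\ge s_0 .\]
By interpolation the error is $\tO(M^{-4})$ in every $H^k$. Thus for $s\ge s_0$ the function $q$ is $\tO(1)$ in $C^k$ and $\tO(M^{1/3})$ in $H^k$.

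\emph{The remainder.} Let $b'=b(\mu_*/\bar\mu)^2$. On the ball $\|\eta_1\|_{k+2}\le A$, with $b'A\ll1$, the sum of the $\mathcal R_i$ is Lipschitz into $\|\cdot\|_k$ with constant
\begin{equation}\label{lip}
\tO\big(r_0M^C+b'A+m(r_0+b'A)^2\big).
\end{equation}
For $\mathcal R_1$ this follows from (\ref{flat}) and $W^c\lesssim\delta^{1/2}\lambda$. The kernel of $\mathcal R_2$ is $\tO(r_0|h|^{-\beta})$. We use the difference $\Delta\partial_x\eta_1$ for $|h|<\lambda$, and we integrate by parts in $h$ for $|h|>\lambda$. This gives the constant $\tO(r_0(m+\delta/\lambda))$. For $\mathcal R_3$ we use that $G_\rho(h,y)$ is even in $y$. Its kernel is therefore bounded by
\[\tO(|h|^{-\beta})\,(r_0+b'A)\,|\Delta\eta_1/h| .\]
The last factor gains $\lambda/|h|$ for $|h|>\lambda$, while $\Delta\eta_x\lesssim(r_0+b'A)\min(1,|h|/\lambda)$. Derivatives and differences are estimated in the same way, with one factor in $L^2$ and all others in $L^\infty$.

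For $s\le s_0$ we have $b'M^{2/3}\le\delta$, so (\ref{lip}) is $\tO(r_0M^C)$. For $s\ge s_0$ we take $A\lesssim M^{1/3}$, and (\ref{lip}) is $\tO(M^{-5/6})$. When the $\mathcal R_i$ are evaluated at $\eta^{(1)}$, the factors in $L^\infty$ can be estimated with $A\lesssim1$. Hence their sum is $\tO((b+Mb^2)M^{1/3})=\tO(M^{-11/12})$. As in Lemma \ref{front}, finitely many Picard iterations now give a negligible residual, and they change $\eta^{(1)}$ by $\tO(M^{-11/12})$. \hfill$\Box$

\section{Thinning of the front}
We now compare the true solution with the sharp front. Put
\[d=y-\eta(x,t),\qquad f=\delta^{-\beta}\theta^s-1_{d<0},\qquad\bar\bv=W+W^c+\delta^\beta\nabla^\bot G_\rho*1_{d<0}.\]
Since $0\le\theta^s\le\delta^\beta$, we have $|f|\le1$ and $df=|d||f|$. This sign is the source of stability. By Lemmas \ref{front} and \ref{wave}, $\Delta\eta_x\lesssim\varpi(h)$, where
\begin{equation}\label{mod}
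\varpi(h)=\frac{|h|}\rho+b\min\Big(1,\frac{|h|}\lambda\Big),\qquad
\delta^\beta\int_{|h|<\rho}\frac{\varpi(h)\,dh}{(|h|+|d|)^{1+\beta}}\lesssim M^{-1/4}\log\Big(2+\frac\rho{|d|}\Big).
\end{equation}
By (\ref{fe}), the derivative of $d$ along $\bar\bv$ is negligible at $d=0$. We differentiate it in $y$, using (\ref{near}) and (\ref{mod}). It follows that, along $\bar\bv$ in the window,
\begin{equation}\label{ref}
\begin{aligned}
\dot d&=-\sigma d+\tO\big(M^{-1/4}|d|\log(2+\rho/|d|)+\delta^{40n}\big),\\
\dot x&=\sigma x+\sigma_1d+\tO\big(M^{-1/4}\rho\log(2+\rho/|d|)\big).
\end{aligned}
\end{equation}
Let $\B_i=\{|x|\le4^iw,\ |d|\le4^i\rho\}$.

\begin{lemma}\label{thin}
For $-5\Lambda\le s\le s_2$ we have $\|f\|_{L^1(\B_1)}\le\delta^{10n}$.
\end{lemma}
{\em Proof:} For $i\ge2$ let
\[\phi_i=\chi\Big(\frac x{4^iw}\Big)\chi\Big(\frac d{4^i\rho}\Big),\qquad I_i(t)=\int\phi_i\,d\,f\,dz\ \ge0.\]
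The scalar $\theta^s$ is transported by $\bv$, and $\phi_id$ vanishes on the front. Hence
\begin{equation}\label{id}
\dot I_i=\int f\,(\partial_t+\bv\cdot\nabla)(\phi_id)\,dz .
\end{equation}
In the moving frame,
\[\bv=\bar\bv+\delta^\beta R_\rho f+R_{\lambda_c}\theta^c+\big[R_\varrho\omega+R^\alpha\theta^+-\delta^\beta\nabla^\bot G_\alpha*1_{d<0}\big].\]
The bracket is negligible in $L^2$ of the window, by (C2), (\ref{sizes}) and $\alpha\le\delta_+$. By Lemma \ref{seeds}, $R_{\lambda_c}\theta^c$ is negligible in $L^2$ where $|d|\le2\lambda_c$. Elsewhere it is at most $\delta^{3/2}\lesssim\delta^{1/2}|d|$, apart from a term which is negligible in $L^1$ by (\ref{R}) with $p$ large. So these terms contribute $\tO(\delta^{1/2}I_{i+1}+\delta^{40n})$ to (\ref{id}).

For $\bar\bv$ we use (\ref{ref}). The logarithm is $\tO(1)$ except where $|d|\le\delta^{50n}$, and that region is negligible. The error terms in (\ref{ref}) thus give $\tO(M^{-1/4}I_{i+1}+\delta^{40n})$. The main part of $\dot d$ gives $-\sigma I_i$. The main part of the derivative of the first cutoff is
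\[\chi'\Big(\frac x{4^iw}\Big)\frac{\Sigma\tau'x+\sigma_1d}{4^iw},\]
which is nonpositive on the support of $\phi_i$ by (\ref{shear}). For $s\ge0$ the second cutoff also gives a nonpositive term, since $\dot\rho/\rho=-\sigma-(2+\nu)\Sigma$. For $-N/2\le s\le0$ its derivative is supported where $|d|\ge\rho_0$. There $f=0$ at all good particles, by Lemma \ref{pure}(ii) and (M3), so this term is negligible.

The term with $R_\rho f$ can be symmetrized, because the kernel is odd. The field $\nabla(\phi_id)$ has modulus of continuity $\tO(\varpi)$. So this term is
\[\lesssim\delta^\beta\iint_{|z-z'|<\rho}\frac{\varpi(|z-z'|)}{|z-z'|^{1+\beta}}\,|f(z)|\,|f(z')|\,dz\,dz',\]
with both points in $\{\phi_{i+1}=1\}$. The part with $|z-z'|\le\delta^{50n}$ is negligible. The kernel is decreasing, so in the rest we may replace $|z-z'|$ by $\max(|x-x'|,\delta^{50n})$. Since $|f|\le1$, we have
\begin{equation}\label{bath}
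\Big(\int|f|\,dy\Big)^2\le4\int|d|\,|f|\,dy
\end{equation}
on every vertical segment. Young's inequality in $x$ and the calculation in (\ref{mod}) now give the bound $\tO(M^{-1/4}I_{i+1})$.

We have shown that
\[\frac d{dt}(\mu I_i)\le\tO\big(M^{-1/4}\mu I_{i+1}+\delta^{40n}\big),\qquad s\ge-N/2 .\]
At $s=-N/2$ we have $\mu I_i\lesssim\delta^{50n}$. We apply the inequality a number of times depending only on $n$, and use $\mu I_i\lesssim1$ at the last stage. This gives $\mu I_2\lesssim\delta^{40n}$. The lemma follows from (\ref{bath}), because $\mu\ge\delta^6$ in the stated range. \hfill$\Box$

\section{The next cell}
Set $\omega_+=\omega+\theta^s+\theta^c$, $\varrho_+=\delta^4$ and $\bu_+=R^{\varrho_+}\omega_+$. By (C2), Lemma \ref{seeds} and Lemma \ref{thin}, in the moving frame
\begin{equation}\label{close}
\bu_+-\bar\bv=O(\delta^{5n})\ \text{ in }C^{n+4}\quad\text{on }\B_0\cap\{d\ge\delta^3\},\quad s\ge-5\Lambda .
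\end{equation}

We need a more precise formula for the horizontal velocity. Let $s\ge s_0$, $\delta^3\le d\lesssim\lambda$ and $x\lesssim M^C\lambda$. By (\ref{near}) and the definition of $v_0$,
\[\bar v_1=v_0+\tO(\lambda)+\delta^\beta\int\big[G_\rho(h,d-\Delta\eta)-1_{|h|>\delta}\,G_\rho(h,\Delta\eta_0)\big]dh .\]
Removing $\eta_1$ from the last term costs $\tO(b\lambda m)$. Removing $\eta_0$ then costs $\tO(r_0M^C\lambda)$; for $|h|>\delta+d$ the change in the integrand is a second difference, of size $\tO(r_0d|h|^{-1-\beta})$. Hence
\begin{equation}\label{hor}
\bar v_1=\sigma x+v_{ph}(1/\lambda)+\lambda m\big[\Gamma(d/\lambda)+\tO(b)\big]+\tO(\lambda).
\end{equation}

Let $x_+(t)$ be defined by $\vartheta(x_+,t)=0$, and let $\Sigma_+=M\sqrt b=M^{3/8}$. The new chart is given, in the moving frame, by
\[t=t_*+s_+/\Sigma_+,\qquad x=x_+(t)+\lambda_*\xi,\qquad y=\lambda_*(y_0-\gamma_1\sqrt b\,\zeta).\]
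The quantities which the definition of a cell requires to be bounded are at most $\delta^{-4}=\Lambda_+^{4/\eps^3}\le\Lambda_+^{n^6}$. The aspect ratio $\gamma_1\sqrt b$ is less than $1/N_+$.

\begin{lemma}\label{pend}
The field $\bu_+$ satisfies (C1) in this chart.
\end{lemma}
{\em Proof:} By (\ref{close}) it suffices to consider $\bar\bv$. On $Q_+$ we have $t-t_*\lesssim N_+M^{-3/8}$. By (M2), this gives $\sigma\lesssim N_+M^{-3/8}$ and $\mu/\mu_*-1\lesssim N_+^2M^{-3/4}$. Moreover $d=y+\tO(b\lambda)$ and $\dot x_+=\sigma x_++v_{ph}(1/\lambda)$. So (\ref{hor}) yields
\[\frac{d\xi}{ds_+}=b^{-1/2}\,\Gamma\big(y_0-\gamma_1\sqrt b\,\zeta\big)+\tO(N_+^2M^{-1/8})=\zeta+\tO(N_+^2M^{-1/8}).\]

For the vertical motion we subtract the equation for $\eta_0$ from the second component of $\bar\bv$. Since $\partial_t\eta_0+\bar v_1\partial_x\eta_0\lesssim r_0M^C\lambda$, we get
\[\bar v_2=-\sigma y+\delta^\beta\int G_\rho\big(h,y-\eta(x+h)\big)\,\partial_x\eta_1(x+h)\,dh+\tO(r_0M^C\lambda).\]
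Removing $\eta_1$ from the kernel costs $\tO(\lambda Mb^2)$. Removing $\eta_0$ costs $\tO(r_0M^C\lambda)$, after an integration by parts in $h$. What remains is a Fourier multiplier applied to (\ref{eta1}). By the argument for (\ref{packet}), it equals
\[\lambda_*Mb\,\big[-\gamma_3B(\vartheta-\Theta)\sin\vartheta+\tO(M^{-1/8})\big].\]
On $Q_+$ we have $\vartheta=\xi+\tO(M^{-1/2})$ and $-\sqrt b\,(\vartheta-\Theta)/\gamma_2=s_++\tO(M^{-1/2})$. Therefore
\[\frac{d\zeta}{ds_+}=-\frac{\bar v_2}{\gamma_1\lambda_*Mb}=a_+(s_+)\sin\xi+\tO(N_+M^{-1/8}).\]
All these estimates are preserved by $(\lambda\nabla)^k$, since $d\asymp\lambda$. The errors are $o(N_+^{-10})$, because $N_+=O(M^\eps)$. \hfill$\Box$

\begin{lemma}\label{confine}
The scalar $\omega_+$ satisfies (C2), and the new tube is contained in the old one.
\end{lemma}
{\em Proof:} Take a chain of $\bu_+$ of cost less than $10\varrho_+$ which ends in $Q_+$, and extend it back to $t=0$ as an orbit. In the old tube $\bu_+-\bu\lesssim\delta^\beta$. By continuity, our path is therefore a chain of $\bu$ of cost $\tO(\delta^\beta)$, and $\Phi\lesssim\delta^\beta$ on it.

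We follow it backward. By (\ref{ref}), (\ref{close}) and (\ref{shear}), it stays in $\B_0$, with
\begin{equation}\label{height}
d=(1+o(1))\,y_0\lambda_*\mu_*/\mu\ \ge\ \delta^{5/2},
\end{equation}
until $d$ reaches $\rho_0/2$. This happens at a time $s^\flat\in[-3\Lambda,0]$. By Lemma \ref{pure}(ii) and (C2), the chain starts at a point where $\omega_+(\cdot,0)=0$.

Suppose that a good particle is within $\delta$ of the chain at a time before $s^\flat$. We join the past of the particle to the rest of the chain by one jump. Lemma \ref{pure}(ii) applies to the resulting chain, and shows that
\begin{equation}\label{empty}
\theta^s=\theta^c=0\quad\text{at all good particles within $\delta$ of the chain, for }s\le s^\flat.
\end{equation}
After $s^\flat$ we use Lemma \ref{thin} and $|\theta^c|\le\theta^s$. Altogether, the integral of $\omega_+$ over $\{\Phi_+<10\varrho_+\}$ is $O(\delta^{10n})$ at all times, and it is zero at $t=0$.

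We improve this bound by an iteration which uses $0\le\omega_+\le1$. For the rest of the proof we drop the index $+$ from $\omega$, $\bu$, $\varrho$ and $\Phi$. Let
\[A_k(t)=\{\Phi+\varrho t<(5+2^{2-k})\varrho\},\qquad m_k=\sup_t\int_{A_k(t)}\omega .\]
Then $m_0\le\varrho^{20}$. Let $\Phi_k$ be a mollification of $\Phi$ in space at the scale $2^{-k}\varrho^3$. Since $|\nabla\bu|\le C/\varrho$, we have $(\partial_t+\bu\cdot\nabla)\Phi_k\ge-C\varrho^2$. Also $|\nabla\Phi_k|\le1$.

Choose $\phi_k=H_k(\Phi_k+\varrho t)$ with $H_k$ nonincreasing and $0\le H_k\le1$. We arrange that $\phi_k=1$ on $A_{k+1}$, that its support is at distance at least $2^{-k}\varrho$ from the complement of $A_k$, and that its first two space derivatives are $O(4^k\varrho^{-4})$. On this support we write
\[\bv=\bu+R_\varrho(\omega1_{A_k})+R_\varrho(\omega1_{A_0\setminus A_k})+R^\alpha\theta^+ .\]
The third term is at most $C\varrho^{-2}\sum_{i<k}4^im_i$. The fourth is at most $\delta_+^{\beta/2}$, apart from a term with $L^1$ norm at most $\delta_+^{150n_+}$. Suppose that these two pointwise bounds add up to less than $\varrho/2$. Then the term $\varrho t$ dominates them, and their contribution to $\frac d{dt}\int\phi_k\omega$, together with that of $\partial_t+\bu\cdot\nabla$, is nonpositive. After symmetrization, the second term contributes at most
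\[C4^k\varrho^{-4}\iint_{A_k\times A_k}\frac{\omega(z)\omega(z')}{|z-z'|}\,dz\,dz'\le C4^k\varrho^{-4}m_k^{3/2}.\]
Since $\int\phi_k\omega=0$ at $t=0$, we obtain
\[m_{k+1}\le C4^k\varrho^{-4}\big(m_k^{3/2}+\delta_+^{150n_+}\big).\]
By induction $m_k\le\varrho^{20(5/4)^k}$, up to and including the first $k$ for which this number is below $\delta_+^{100n_+}$. The same induction justifies the supposition above. Every $A_k$ contains $\{\Phi\le4\varrho\}$, so (C2) holds. \hfill$\Box$

\begin{lemma}\label{distortion}
If $\gamma_0$ is small and $L$ is large, depending only on $\beta$, then $\bu_+$ satisfies (C3).
\end{lemma}
{\em Proof:} Consider an orbit of $\bu_+$ which is in $Q_+$ at $t_-=t_*-N_+/\Sigma_+$. We show that its linearized flow is bounded by $\exp\tO(1)$ on $[0,t_-]$. This suffices, because $\log(1/\delta_+)=\delta^{-\eps^3}$. Before $s^\flat$ we have $\nabla\bu_+\lesssim1$ on the orbit, by (\ref{empty}), (C2) and (\ref{R}) at the length $\delta$. After $s^\flat$ we have (\ref{height}), and by (\ref{close}) we may use $\bar\bv$ in all estimates.

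We first show that the orbit does not meet the wave packet until just before $t_-$. For $s\ge s_0$, formulas (\ref{hor}) and (\ref{height}) give
\[\frac d{dt}(\vartheta-\Theta)=M\Big(\frac{\mu_*}\mu\Big)^\beta\Big[\Gamma\Big(y_0\frac{\mu_*^2}{\mu^2}\Big)-\gamma_2+o(1)\Big]+\tO(1).\]
This also keeps $x\lesssim M^C\lambda$, as (\ref{hor}) requires. Choose $\gamma_0$ so that $\Gamma(y_0(1-\gamma_0)^2)\le\gamma_2/4$. Then the right side is at most $-\gamma_2M/4$ for $s\ge s_1$. For $s\le s_1$ we have $\mu/\mu_*\ge\frac12e^{s_1-s}$. So the integral of the positive part over these times is at most $C_\beta M/\Sigma$, with $C_\beta$ independent of $L$. Choose $L$ with $\gamma_2L/4\ge C_\beta+2$.

At the time $t_-$ we have $\vartheta-\Theta=\gamma_2(N_++o(1))/\sqrt b$. Going backward, this quantity leaves the support of $B$ and never returns. More precisely, its distance $X$ from that support satisfies
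\begin{equation}\label{away}
M(t_--t)\lesssim X\qquad\text{for }t(s_0)\le t\le t_--20/\Sigma_+ .
\end{equation}

Let $(P_1,P_2)$ be the components of $\bar\bv$ in the area preserving coordinates $(x,d)$. Then
\[P_1=(W_1+W_1^c)(x,\eta+d)+\delta^\beta\int G_\rho(h,d-\Delta\eta)\,dh,\qquad P_2=-\int_0^d\partial_xP_1,\]
up to a negligible term in $P_2$. Put $\mathsf w=d+\delta^\beta d^{1-\beta}$. Apart from factors $\log(2+\rho/d)$, which are harmless both on the orbit and after averaging over $(0,d)$,
\[\partial_xP_1\lesssim1,\qquad d\,\partial_dP_1\lesssim\mathsf w,\qquad
\partial_x^2P_1\lesssim\Xi:=\frac1\rho+1_{s\ge s_0}\,\frac b\lambda\Big(M^{1/12}+\frac M{1+X}\Big).\]
The first two bounds follow from (\ref{mod}) and direct differentiation. For the third, the local part of $P_1$ gives $\tO(1/\rho+|\eta_{xx}|)$, and the integral gives
\[\delta^\beta\int\big[\partial_y^2G_\rho\,(\Delta\eta_x)^2-\partial_yG_\rho\,\Delta\eta_{xx}\big]dh .\]
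For $s\le s_0$ this is $\tO(1/\rho)$ by Lemma \ref{wave}. For $s\ge s_0$ the first term is $\tO(1/\rho+b^2M/\lambda)$. In the second term, $\eta_0$ gives $\tO(1/\rho)$ and the error in (\ref{eta1}) gives $\tO(bM^{1/12}/\lambda)$. The packet in (\ref{eta1}) gives $\tO(bM/\lambda)$. If $X\ge1$, it is supported in $|h|\ge\lambda X$, and one integration by parts gains a factor $1/X$.

For a solution $(x',d')$ of the linearized equations, the norm $|x'|/\mathsf w+|d'|/d$ therefore changes at the rate $\tO(1+\Xi\mathsf w)$. We have $\mathsf w\lesssim\rho$ throughout, and $\mathsf w\lesssim M\lambda$ for $s\ge s_0$. Hence
\[\Xi\mathsf w\lesssim1+1_{s\ge s_0}\,M^{3/4}/(1+X).\]
By (\ref{away}), the integral of this rate up to $t_--20/\Sigma_+$ is $\tO(1)$. On the last interval, of length $20/\Sigma_+$, we replace the weight $\mathsf w$ by $M\lambda_*/\Sigma_+$. The rate is then $\tO(\Sigma_+)$. The changes of norm cost only powers of $\delta$, which completes the proof. \hfill$\Box$

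\medskip
Thus $\omega_+$ has an $(n_+,\delta_+,\bc_+)$-cell. Its chart was obtained by solving ordinary differential equations and by finitely many iterations. It therefore depends continuously on the solution, the old chart and the parameters. It remains to start the induction.

\begin{lemma}\label{first}
Let $\omega=\theta^c=0$. There is a smooth datum $\theta^s(\cdot,0)$, depending continuously on $\bc_+$, such that $\theta^s$ has an $(n_+,\delta_+,\bc_+)$-cell for every $\theta^+$ as in (\ref{sizes}). At $t=0$ the tube of this cell lies in $|z|\le1/4$.
\end{lemma}
{\em Proof:} We put the thin front and its wave directly into the datum. Take $\bu=0$, $S=0$, $\mu=1$, $r=w=\rho=r_0$ and $\ell=\lambda=\lambda_*$. We work on $[0,2t_*]$, with $t_*=N_+/\Sigma_+$. Let
\[\eta_1(x,0)=b\ell\re\big(e^{i(x/\ell+\Theta(0))}B(x/\ell)\big),\qquad
\theta^s(\cdot,0)=\delta^\beta\chi(4|z|)\,\chi_2\Big(\frac{\eta_1(x,0)-y}{\delta^{40n}}\Big).\]
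The preceding proofs apply, with the following simplifications.

In Lemma \ref{front} we start from $\eta_0=0$ and translate along the orbit of $R^\rho\theta^s$ through the origin. The left side of (\ref{E}) is just the time derivative, so no condition (M1) arises. In Lemma \ref{wave} there is no force, and $t(s_0)$ is replaced by $0$. In Lemma \ref{thin} the $I_i$ are negligible at $t=0$, and the cutoffs have no main terms because $S=0$. Lemma \ref{pend} is unchanged. In Lemma \ref{confine}, formula (\ref{height}) holds back to $t=0$, so the chains start near the origin and outside the support of $\theta^s$. Finally (C3) is trivial, since $t_-=0$. \hfill$\Box$

\section{Weak convergence and blow up}
By a weak solution we mean a function $\theta\in L^\infty([0,\infty);L^1\cap L^\infty)$, weakly continuous in time, which satisfies (\ref{sqg}) in the sense of distributions.

\begin{theorem}\label{main}
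Let $0<\beta\le1$, and let $\Omega$ be the plane or the torus. There are a nonnegative $\theta_0\in C_c^\infty(\Omega)$, a time $T<\infty$ and a weak solution $\theta$ of (\ref{sqg}) with the following properties.
\begin{itemize}
\item[(i)] The function $\theta(\cdot,T)$ satisfies (\ref{rough}). In particular it belongs to no $C^\gamma$ with $\gamma>0$, and to no $H^s$ with $s>1/2$.
\item[(ii)] The classical solution with datum $\theta_0$ coincides with $\theta$ on its maximal interval $[0,T^*)$. Consequently
\[T^*\le T\qquad\text{and}\qquad\int_0^{T^*}\|\nabla\theta(t)\|_{L^\infty}\,dt=\infty .\]
\end{itemize}
\end{theorem}
{\em Proof:} \emph{The scales.} The results above hold for $n\ge n_0$ and $\delta\le\delta_*(n)$. By Lemma \ref{seeds}, we may also assume that the right sides of (M3) have $C^k$ norm at most $\delta^{\beta/2}$ for $k\le n/C$, where $C$ depends only on $\beta$. Start from $n_0$ and $\delta_0\le\delta_*(n_0)$, and put $\delta_{j+1}=(\delta_j)_+$. Let $n_{j+1}=n_j+1$ if $\delta_{j+1}\le\delta_*(n_j+1)$, and $n_{j+1}=n_j$ otherwise. Then $n_j\to\infty$.

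\emph{The fixed point.} Fix $J\ge1$, and take $\alpha=\delta_{J+1}$ and $\bc_{J+1}=0$. The unknowns are the datum $\theta_0^s$ of the first layer and, for $1\le j\le J$, the vector $\bc_j$, the number $s_{*j}$ and the pair of data $(\theta_j^s,\theta_j^c)$.

The vectors and numbers range over the balls and intervals specified earlier. The functions range over the smooth functions supported in $|z|\le1/3$ which obey (\ref{sizes}) and, for every $k$, the $C^k$ bounds of Lemma \ref{seeds}. For $\theta_0^s$ we use the suprema over $\bc_1$ of the $C^k$ norms of the datum in Lemma \ref{first}. The product $\mathcal K$ of these sets is convex, compact and metrizable. Each point of $\mathcal K$ determines, continuously, the solution of (\ref{pb}) with datum
\begin{equation}\label{datum}
\theta_0^s+\sum_{j=1}^J(\theta_j^s+\theta_j^c).
\end{equation}

We impose one equation for each unknown, in the order $\theta_0^s$, $\bc_1$, $s_{*1}$, $(\theta_1^s,\theta_1^c)$, $\bc_2$, and so on. The first says that $\theta_0^s$ is the datum of Lemma \ref{first} for the vector $\bc_1$. The equations of step $j$ are
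\[\bc=\bc-\big(D^{(k)}(\pi)\big)_{k\le n}+{\bf p},\qquad s_*=\operatorname{proj}\big(s_*-\sigma(t(s_*))\big),\qquad\text{and (M3)},\]
where $\operatorname{proj}$ is the projection onto $[s_1+L,s_1+L+1]$. By (\ref{mel}), the right side of the first is $O(N^{-2})$, so it lies in the ball $|\bc|\le N^{-3/2}$. This equation is (M1). The second is equivalent to (M2), because of the signs of $\sigma$ at the endpoints.

By induction, using section 7, the right side of each equation is defined and continuous on the closed subset of $\mathcal K$ where all preceding equations hold. It takes values in the corresponding factor of $\mathcal K$. Dugundji's theorem \cite{Du} states that a continuous map from a closed subset of a metric space into a convex subset of a locally convex space extends continuously to the whole space, with values in the same set. We extend each right side in this way. The Schauder--Tychonoff theorem gives a fixed point of the resulting map $\mathcal K\to\mathcal K$. At this point the original equations hold, one after the other.

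Let $\theta^J$ be the corresponding solution of (\ref{pb}). The time intervals of its cells are nested, and we pick $T_J\le1$ in the last one. For $1\le j\le J$, condition (C2), Lemma \ref{seeds} and Lemma \ref{thin} give a rigid frame and a $1$-Lipschitz function $\eta$, with $|\eta|\le\delta_j/2$, such that
\begin{equation}\label{jump}
\int_{|x|,|y|\le\delta_j}\big|\theta^J(\cdot,T_J)-\delta_j^\beta1_{y<\eta(x)}\big|\,dz\le2\delta_j^{10n_j}.
\end{equation}
The origins of these frames lie in the first cell, hence in a fixed bounded set.

\emph{The limit.} For each $k$, all but finitely many layers have $C^k$ norm at most $2\delta_j^{\beta/2}$. So the data (\ref{datum}) are bounded in every $C^k$, uniformly in $J$. Along a subsequence they converge in $C^\infty$ to some $\theta_0\ge0$, and $T_J\to T$. For a test function $\phi$,
\[\frac d{dt}\int\phi\,\theta^J=\frac12\iint\big(\nabla\phi(z)-\nabla\phi(z')\big)\cdot\nabla^\bot(G-G_\alpha)(z-z')\,\theta^J(z)\theta^J(z')\,dz\,dz'.\]
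The kernel is $O(|z-z'|^{-\beta})$ uniformly in $\alpha$, and the $\theta^J$ are bounded in $L^1\cap L^\infty$. As in \cite{Re}, a further subsequence therefore converges weakly, locally uniformly in time, to a weak solution $\theta$. By a diagonal argument the frames and the functions $\eta$ converge for each $j$. Thus (\ref{jump}) holds for $\theta(\cdot,T)$ and every $j\ge1$.

Let $e_j$ be the vertical vector of length $\delta_j^{5n_j}$ in the $j$-th frame. The strip $|x|\le\delta_j$, $\eta-|e_j|<y<\eta$ has area $2\delta_j|e_j|$. By (\ref{jump}), the mean of $|\theta(\cdot+e_j,T)-\theta(\cdot,T)|$ over this strip is at least $\delta_j^\beta/2$. Hence
\[\|\theta(\cdot+e_j,T)-\theta(\cdot,T)\|_{L^p}\ge\tfrac12\,\delta_j^2\,|e_j|^{1/p}=\tfrac12\,|e_j|^{\frac1p+\frac2{5n_j}}.\]
Since $n_j\to\infty$, this proves (i).

\emph{Comparison with the classical solution.} Let $\hat\theta$ be the classical solution, with velocity $\hat\bv$, on a compact subinterval of $[0,T^*)$. Put $f=\theta^J-\hat\theta$ and $\psi^\alpha=(G-G_\alpha)*f$. Then
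\[\partial_tf+\hat\bv\cdot\nabla f+\nabla^\bot\psi^\alpha\cdot\nabla\theta^J+(R^\alpha\hat\theta-\hat\bv)\cdot\nabla\theta^J=0 .\]
We multiply by $\psi^\alpha$ and integrate in space and time. The third term vanishes. After an integration by parts the fourth tends to zero, because $R^\alpha\hat\theta\to\hat\bv$ in $L^2$. Since $f$ is bounded in $L^1\cap L^\infty$, we may replace $\psi^\alpha$ by $\psi=G*f$ in the first term, and after symmetrization in the second, with an error $O(\alpha)$.

Now $\int f\psi$ is a constant multiple of $\iint|\psi(z)-\psi(z')|^2|z-z'|^{\beta-4}\,dz\,dz'$, with the kernel periodized on the torus. Integration by parts in the corresponding bilinear form gives
\[\Big|\int f\,\hat\bv\cdot\nabla\psi\Big|\le C\|\nabla\hat\bv\|_{L^\infty}\int f\psi .\]
By Gr\"onwall's lemma $\int f\psi\to0$ as $J\to\infty$, so $\theta=\hat\theta$ on $[0,T^*)$. By (i) we must have $T^*\le T$. The last assertion is the continuation criterion recalled in the introduction. \hfill$\Box$

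\medskip
\noindent{\em Remark 1:}\\
Take $\beta=1$ on the torus, and subtract the mean from $\theta_0$. This is the setting of \cite{KT}; let $\theta^\alpha$ now denote the solutions of the regularization introduced there. The strong convergence theorem of that paper gives $\alpha\|\nabla\theta^\alpha(t)\|_{L^2}\to0$ for each $t<T^*$. So the solution of Theorem \ref{main} blows up although
\[\sup_{t\in[0,T^*)}\liminf_{\alpha\to0}\alpha\|\nabla\theta^\alpha(t)\|_{L^2}=0 .\]
The criterion of \cite{KT}, taken over the maximal interval of existence, is therefore not necessary for blow up. We do not know whether this quantity becomes positive when times $t\ge T^*$ are included.

\end{document}
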